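\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\N}{\mathbf{N}}
\newcommand{\de}{\delta}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\stm}[1]{\par\medskip\noindent{\bf #1:}\ }
\newcommand{\pf}{\par\smallskip\noindent{\bf Proof.}\ }
\newcommand{\eop}{\hfill$\Box$\par\medskip}
\newcommand{\sect}[1]{\par\bigskip\begin{center}{\large\bf #1}\end{center}\nopagebreak}
\begin{document}

\begin{center}
{\Large\bf The optimal constant of convex unconditionality\\[2pt]
and quasi-greedy subsequences\\[4pt]
of weakly null sequences}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip
{\sc Abstract.} {\em The constants of convex unconditionality and of Elton's near unconditionality of weakly null sequences are shown to be uniformly bounded, with supremum $2$ in both cases. Every normalized weakly null sequence has a quasi-greedy subsequence with constant $2+\e$, and this is best possible. Hence every infinite dimensional Banach space contains a quasi-greedy basic sequence.}

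\bigskip
\noindent{\bf INTRODUCTION}

\medskip
This paper determines the best constants in three forms of partial unconditionality of weakly null sequences. The first form is due to S. Argyros, S. Mercourakis and A. Tsarpalias [A--M--T].

\stm{Definition} A normalized sequence $(x_n)$ is {\em convexly unconditional with modulus} $C:(0,1)\to(0,\infty)$ if, for every $\de\in(0,1)$, the conditions $\sum|a_n|\le1$ and $\|\sum a_nx_n\|>\de$ imply that $\|\sum\varepsilon_na_nx_n\|>C(\de)$ for all signs $(\varepsilon_n)$.

\medskip
Theorem A of [A--M--T] says that every normalized weakly null sequence has a subsequence with some modulus. The modulus obtained there is at most of order $\de^2$. S. Dilworth, E. Odell, Th. Schlumprecht and A. Zs\'ak [D--O--S--Z] recast the property in terms of projections and related it to two others. For a finite combination $x=\sum a_nx_n$ and $E\subset\N$ we write $Ex=\sum_{n\in E}a_nx_n$.

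\stm{Definition} Let $(x_n)$ be a normalized basic sequence with basis constant at most $\theta$, and let $0<\de\le1$. Consider the inequality $\|Ex\|\le\theta\|x\|$. We say that, with constant $\theta$, the sequence is

(a) {\em $\de$-convex unconditional} if the inequality holds whenever $\de\sum_{n\in E}|a_n|\le\|Ex\|$;

(b) {\em $\de$-near unconditional} if it holds whenever $\sup|a_n|\le1$ and $E\subset\{n:|a_n|\ge\de\}$;

(c) {\em quasi-greedy} if it holds whenever $E=\{n:|a_n|\ge\tau\}$ for some $\tau>0$.

\noindent We denote by $A(\de)$ the infimum of all $\theta$ such that every normalized weakly null sequence has a $\de$-convex unconditional subsequence with constant $\theta$. The number $K(\de)$ is defined in the same way from (b).

\medskip
Property (b) goes back to J. Elton [E], and property (c) to S. Konyagin and V. Temlyakov [K--T]. The best upper bounds known for $A(\de)$ and $K(\de)$ were of order $\log(1/\de)$ ([D--K--K], [D--O--S--Z]), and the best lower bound was $\sup_\de K(\de)\ge5/4$ [D--O--S--Z]. Whether these functions are bounded is the central question of [D--O--S--Z]; see also [D--L--T]. We prove the following.

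\stm{Theorem A} (a) $\sup_\de A(\de)=2$. In particular, for all $\de\in(0,1]$ and $\e>0$, every normalized weakly null sequence has a $\de$-convex unconditional subsequence with constant $2+\e$.

(b) Let $C:(0,1)\to(0,\infty)$ satisfy $\sup_\de C(\de)/\de<1/4$ and $\lim_{\de\to0}C(\de)/\de=0$. Then every normalized weakly null sequence has a subsequence which is convexly unconditional with modulus $C$. The condition on the limit is necessary.

\stm{Theorem B} $\sup_\de K(\de)=2$.

\medskip
It is also asked in [D--O--S--Z] whether every normalized weakly null sequence has a quasi-greedy subsequence, and it is shown there that boundedness of $K(\de)$ would imply this. The answer was known to be positive when the sequence has a spreading model not equivalent to the basis of $c_0$. In that case the constant $3+\e$ was obtained in [D--K--K], and R. Causey and S. Dilworth [C--D] improved it to $1+\e$.

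\stm{Theorem C} For every $\e>0$, every normalized weakly null sequence has a subsequence which is quasi-greedy with constant $2+\e$. The number $2$ cannot be replaced by a smaller one.

\stm{Corollary} Every infinite dimensional Banach space contains a quasi-greedy basic sequence.

\medskip
Quasi-greedy cannot be replaced by unconditional in either statement, by the examples of Maurey and Rosenthal [M--R] and of Gowers and Maurey [G--M]. One constant is not determined here: the best number which can replace $1/4$ in Theorem A(b) is only shown to lie in $[1/4,1/3]$.

The logarithmic bounds come from sorting coefficients by order of magnitude and treating each class separately. We treat all the classes together, as colours. A sequence without a good subsequence produces a well founded tree of coloured finite sets. One then needs two branches which meet only at points of equal colour, and such that one of them contains most of the coloured points of the other. This way of looking at the problem is taken from [D--O--S--Z], whose Matching Lemma deals with colours occupying successive sets. We show that, for an arbitrary colouring, only a bounded number of points has to be left unmatched (Theorem 2.2). This rests on a self-embedding theorem for coloured forests (Theorem 1.7), which we deduce from the well quasi-ordering of infinite trees.

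As a consequence the relevant projections cost only $1+\e$ outside a set of bounded size (Proposition 4.1). That set costs another $1+\e$. The examples in the third section show that both losses can occur together.

\stm{Notation} Scalars are real. For an infinite $M\subset\N$, $[M]$ is the set of infinite subsets of $M$. For $E,F\subset\N$, $E<F$ means that every element of $E$ is smaller than every element of $F$. A {\em tree} is a partially ordered set with a least element, its root, in which the predecessors of each element form a finite chain. Increasing sequences in a quasi-ordered set need not be strictly increasing.

\medskip
We use two known theorems. The first is a special case of the theorem of Nash-Williams [N--W] on infinite trees, in the labelled form due to Laver [L]. For finite chains it is Higman's lemma [H].

\stm{0.1. Theorem} Let $T_1,T_2,\dots$ be trees without infinite chains, whose elements are coloured from one finite set of colours. Then there exist $i<j$ and a strictly increasing, colour preserving map from $T_i$ into $T_j$.

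\stm{0.2. Theorem} Let $(x_n)$ be a normalized weakly null sequence and $\e>0$.

(a) (Odell [O]; see also [C--D, Theorem 1].) For every $q\in\N$ there is a subsequence such that $\|Hx\|\le(1+\e)\|x\|$ for all $x$ in its span and all sets $H$ with $|H|\le q$.

(b) ([C--D, Section 3].) If no subsequence of $(x_n)$ generates a spreading model equivalent to the basis of $c_0$, then some subsequence is quasi-greedy with constant $1+\e$.

\sect{1. Coloured forests}

In this section $\Gamma$ is a fixed finite set of colours.

\stm{1.1. Definition} A {\em forest} is a countable, possibly empty, partially ordered set $F$ with a colouring $c:F\to\Gamma$, such that $F$ has no infinite chain and the predecessors of each element form a chain. For $u\in F$ we set $F_{>u}=\{v\in F:v>u\}$. As there are no infinite chains, we may argue by induction, passing from the forests $F_{>u}$ to $F$. In this way we define the following relations.

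(a) $F\le G$ if for every $u\in F$ there is $v\in G$ with $c(v)=c(u)$ and $F_{>u}\le G_{>v}$.

(b) For an integer $N\ge0$, $F\ll_NG$ if for every $u\in F$ one of the following holds:

\hspace{1em}($\alpha$) there are $v<w$ in $G$ with $c(v)=c(u)$ and $F_{>u}\ll_NG_{>w}$;

\hspace{1em}($\beta$) $N\ge1$ and $F_{>u}\ll_{N-1}G$.

\medskip
Both relations describe games. The first player plays a strictly increasing sequence in $F$. The second answers, move by move, with a strictly increasing sequence of the same colours in $G$. Then $F\le G$ means that the second player has a strategy for always answering. In particular a strictly increasing colour preserving map from $F$ into $G$ gives $F\le G$. In the game for $F\ll_NG$ the second player must use up one extra element after each answer, but may pass $N$ times.

The {\em product} $FG$ is obtained by placing a copy of $G$ above each maximal element of $F$, with $\emptyset G=G$. It is associative up to isomorphism, and $(FG)_{>u}=F_{>u}G$ for $u\in F$. We identify $\gamma\in\Gamma$ with the one point forest of colour $\gamma$.

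\stm{1.2. Lemma} (a) The relation $\le$ is a quasi-order. We have $F\le FG$ and $G\le FG$, and the product is monotone in both factors.

(b) If $F'\le F\ll_NG\le G'$ and $N\le N'$, then $F'\ll_{N'}G'$.

(c) If $F\ll_NG$ and $F'\ll_{N'}G'$, then $FF'\ll_{N+N'}GG'$.

(d) If $F\ll_NG$ and $\gamma\in\Gamma$, then $\gamma F\ll_{N+1}G$.

(e) If $F\le G$ and $F\ll_NG$, then $F\ll_0G^{3N+1}$.

\pf Parts (a), (b) and (c) follow by composing strategies or using them one after the other. In (d) the second player passes if the root is played.

For (e), the second player starts by following a strategy for $F\ll_NG$ in the first factor of $G^{3N+1}$. When it calls for a pass, the player answers instead in the next factor, where the required colour occurs because $F\le G$, and takes the extra element in the factor after that. The rest of the game could be won inside $G$ with one pass fewer, and it is played in a third new factor. This happens at most $N$ times. \eop

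Our aim is to show that every forest satisfies $F\ll_NF$ for some $N$. The induction needs a larger class of objects.

\stm{1.3. Definition} Let $\cA_0$ be the class of forests. Let $\cA_{d+1}$ be the class of all sequences $S=(S_i)_{i\in\N}$ in $\cA_d$ with $S_1\le S_2\le\cdots$. For $S,S'\in\cA_{d+1}$ we put
\begin{align*}
S\le S'&\iff\text{for every $i$ there is $j$ with }S_i\le S'_j,\\
S\ll_NS'&\iff\text{for every $i$ there is $j$ with }S_i\ll_NS'_j,
\end{align*}
and $SS'=(S_iS'_i)_{i\in\N}$. The elements of $\cA_d$ are called {\em arrays of depth $d$}.

\medskip
The map $\iota:\cA_d\to\cA_{d+1}$ is defined by $\iota F=(F,F,\dots)$ for a forest $F$, and by $\iota S=(\iota S_i)_i$ for $d\ge1$. It commutes with products, and it preserves and reflects $\le$ and $\ll_N$. We use it to regard $\cA_d$ as a part of $\cA_{d+1}$, and we set $\cA=\bigcup_d\cA_d$.

In Definition 1.3 the index $j$ can always be increased. So, by induction on $d$, {\em Lemma 1.2 holds for arrays}. Another induction on $d$ shows that $S_i\le S$ for every term $S_i$ of an array $S$.

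\stm{1.4. Lemma} $\cA$ is well quasi-ordered by $\le$. That is, in every sequence of arrays some member is $\le$ a later one.

\pf Take two new colours $\diamond$ and $*$. For a forest $F$ let $\widehat F$ be $F$ with a new root of colour $\diamond$. For $S\in\cA_{d+1}$ let $\widehat S$ be the disjoint union of the trees $\widehat{S_i}$ with a new root of colour $*$. By Theorem 0.1 it is enough to show that a strictly increasing colour preserving map $\phi:\widehat S\to\widehat{V}$ forces $S\le V$.

We use induction on the depth of $V$. If $V$ is a forest, then $S$ is a forest too, $\phi$ maps root to root, and $S\le V$. Let $V$ have positive depth. If $\phi$ does not map root to root, then its range lies in some $\widehat{V_j}$, and $S\le V_j\le V$. Otherwise $S$ has positive depth and $\phi$ maps each $\widehat{S_i}$ into some $\widehat{V_j}$. Then $S_i\le V_j$, and so $S\le V$. \eop

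We shall use the following standard properties of a well quasi-ordered set.

(W1) Every sequence has an increasing subsequence.

(W2) Every nonempty subset has minimal elements, and each of its members lies above one of finitely many of them.

(W3) Every countable subset contains finitely many increasing sequences such that each of its members lies below a term of one of them.

\noindent The last holds because a well quasi-ordered set is a finite union of upward directed subsets.

\stm{1.5. Lemma} For every $S\in\cA_d$ there is a finite set $\cZ$ of arrays of the form $\gamma Y$, with $\gamma\in\Gamma$ and $Y\in\cA_{d+1}$, such that:

(i) $Z\le S$ for all $Z\in\cZ$;

(ii) if $V\in\cA_d$, $N\ge0$ and $Z\ll_NV$ for all $Z\in\cZ$, then $S\ll_NV$.

\pf Let $d=0$. For each $\gamma$ apply (W3) to $\{S_{>u}:u\in S,\ c(u)=\gamma\}$, and put $\gamma Y$ in $\cZ$ for each of the resulting sequences $Y$. Clearly (i) holds. Under the hypothesis of (ii) we have $c(u)S_{>u}\ll_NV$ for every $u\in S$. At the root, this relation gives the condition which $S\ll_NV$ requires of $u$.

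Now let $S\in\cA_{d+1}$, and let $\cZ_i$ be a set which works for $S_i$. For each $\gamma$ apply (W3) to $\{Y\in\cA_{d+1}:\gamma Y\in\bigcup_i\cZ_i\}$, and put $\gamma Y'$ in $\cZ$ for each of the resulting sequences $Y'\in\cA_{d+2}$. Every term of $\gamma Y'$ is $\le$ some $S_i$, which gives (i).

Assume the hypothesis of (ii) and fix $i$. Each $Z\in\cZ_i$ lies below a term of a member of $\cZ$, so $Z\ll_NV_j$ for all large $j$. Since $\cZ_i$ is finite, one $j$ serves for all of them. Then $S_i\ll_NV_j$ by the choice of $\cZ_i$. Hence $S\ll_NV$. \eop

\stm{1.6. Lemma} Let $S,Q,P_1,\dots,P_r\in\cA_d$ satisfy $P_k\not\le\emptyset$ and $P_kQ\not\le S$ for $k=1,\dots,r$. Then there are $L,U\in\cA_d$ such that:

(i) $L\le S$, $U\le S$ and $S\le LU$;

(ii) $P_k\not\le L$ for every $k$;

(iii) $\gamma Q\not\le U$ for every $\gamma\in\Gamma$.

\pf Let $d=0$. Set $L=\{u\in S:Q\le S_{>u}\}$ and $U=S\setminus L$. The set $L$ is downward closed, so every chain of $S$ runs first through $L$ and then through $U$. This gives (i). If $\gamma Q\le U$, then $Q\le S_{>u}$ for some $u\in U$, which is absurd. This gives (iii).

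Suppose that $P_k\le L$. Then $L\ne\emptyset$, and so $Q\le S$. In the game for $P_kQ\le S$ let the second player answer the moves in $P_k$ inside $L$. When the first player enters a copy of $Q$, either nothing has been played yet or the last answer $u$ satisfies $Q\le S_{>u}$. In both cases the second player can go on. Thus $P_kQ\le S$, a contradiction.

For arrays of depth $d+1$, choose $i$ so large that $(P_k)_i\not\le\emptyset$ and $(P_k)_iQ_i\not\le S_j$ for all $k$ and all $j$. For each $j$, the inductive hypothesis applied to $S_j$, $Q_i$ and the $(P_k)_i$ gives $L_j,U_j\in\cA_d$. By (W1) there are $j_1<j_2<\cdots$ along which both sequences increase. Put $L=(L_{j_l})_l$ and $U=(U_{j_l})_l$. Since $S_l\le S_{j_l}\le L_{j_l}U_{j_l}$, we obtain (i). The index $i$ witnesses (ii) and (iii). \eop

\stm{1.7. Theorem} For every array $S$, and in particular for every forest, there is $N$ such that $S\ll_NS$.

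\pf Call an array {\em stable} if it has this property, and suppose that unstable arrays exist. Among the $\le$-minimal unstable arrays choose one, $S$, of least depth $d$. Thus every unstable $S'\le S$ satisfies $S\le S'$.

\smallskip
\noindent{\sl Claim:} There is $\gamma\in\Gamma$ with $\gamma S\le S$.

Take $\cZ$ from Lemma 1.5. If all its members were stable, there would be one $N$ with $Z\ll_NZ\le S$ for all $Z\in\cZ$. Then $S\ll_NS$ by Lemma 1.5(ii). So some $Z=\gamma Y\in\cZ$ is unstable. The array $Y$ is unstable too, because $Y\ll_NY$ would give $Z\ll_{N+1}Y\le Z$. Since $Y\le Z\le S$, minimality gives $S\le Y$. Therefore $\gamma S\le\gamma Y\le S$, as claimed.

\smallskip
It follows that $d\ge1$. Indeed, if $S$ were a forest, repeated use of $\gamma S\le S$ would give an infinite chain $u_1<u_2<\cdots$ with $S\le S_{>u_n}$.

By (W2) there are $P_1,\dots,P_r$ in the set $\{P\in\cA_d:PS\not\le S\}$ such that every member of this set lies above one of them. None of them is $\le\emptyset$. Apply Lemma 1.6 with $Q=S$ to get $L$ and $U$. By (ii) of that lemma $LS\le S$, and hence
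\[L^nS\le S\quad\text{for all }n.\]
By (iii) and the Claim, $S\not\le U$. So $U$ is stable, say $U\ll_NU$.

\smallskip
\noindent{\sl Case 1:} $L$ is stable. By Lemma 1.2(e), $L\ll_0L^n$ for some $n$. Then
\[S\le LU\ll_NL^nU\le L^nS\le S,\]
so $S$ is stable.

\smallskip
\noindent{\sl Case 2:} $L$ is unstable. Then $S\le L$, and so $S^n\le S$ for all $n$. Every term $S_i$ is stable, since otherwise it would be a minimal unstable array of depth $d-1$. By Lemma 1.2(e), $S_i\ll_0S_i^n$ for some $n$ depending on $i$. Since $S^n\le S$, there is $j$ with $S_i^n\le S_j$. Thus $S_i\ll_0S_j$. As $i$ was arbitrary, $S\ll_0S$.

\smallskip
Both cases contradict the choice of $S$. \eop

\stm{1.8. Remark} For increasing sequences of finite chains, the theorem can be read off from Jullien's description [J] of the directed downward closed sets of words. That description was the model for the general statement.

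\sect{2. Matching two branches}

\stm{2.1. Definition} A {\em front} on an infinite set $M\subset\N$ is a family $\cB$ of nonempty finite subsets of $M$ such that every member of $[M]$ has exactly one initial segment in $\cB$. We denote by $\cT$ the set of all initial segments of members of $\cB$, ordered by end extension.

\medskip
The set $\cT$ is a tree without infinite chains, with root $\emptyset$, and $\cB$ is its set of maximal elements. If $u\in\cT\setminus\cB$, $m\in M$ and $u<\{m\}$, then $um:=u\cup\{m\}$ belongs to $\cT$. We fix a free ultrafilter $\cU$ on $M$. The words ``almost all'' refer to $\cU$.

\stm{2.2. Theorem} Let $\cB$ be a front on $M$, let $\Gamma$ be a finite set containing $0$, and let a colouring $c_s:s\to\Gamma$ be given for each $s\in\cB$. Then there is $N\in\N$ with the following property. For any sets $W(u,v)\in\cU$ $(u,v\in\cT)$ there are $s,t\in\cB$ such that:

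(i) $c_s(n)=c_t(n)\ne0$ for all $n\in s\cap t$;

(ii) at most $N$ points $n\in t\setminus s$ have $c_t(n)\ne0$;

(iii) $n\in W(s\cap[1,n),\,t\cap[1,n))$ for all $n\in s\cup t$.

\pf We divide the proof into two stages.

\medskip
\noindent{\bf The trees $T(u)$.} Working downwards from $\cB$, we define for each $u\in\cT$ a map $c_u:u\to\Gamma$, a colour $c(u)$, and a tree $T(u)\subset\cT$ with root $u$, coloured by $c$. If $u\in\cB$, then $c_u$ is given, and we set $c(u)=0$ and $T(u)=\{u\}$.

Let $u\notin\cB$. Since $\Gamma$ is finite, we can choose $c_u$ and $c(u)$ so that almost all $m$ satisfy
\begin{equation}\label{col}
c_{um}\text{ extends }c_u\quad\text{and}\quad c_{um}(m)=c(u).
\end{equation}
Almost all $m$ also satisfy
\begin{equation}\label{mon}
T(um)\le T(um')\quad\text{for almost all }m'.
\end{equation}
Otherwise we could choose $m_1<m_2<\cdots$ with $T(um_i)\not\le T(um_j)$ for all $i<j$, contrary to Lemma 1.4. Let $D(u)\in\cU$ be the set of $m$ satisfying (\ref{col}) and (\ref{mon}), and set
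\[T(u)=\{u\}\cup\bigcup_{m\in D(u)}T(um).\]
By (\ref{col}), if $s\in\cB\cap T(\emptyset)$, then $c_s(n)=c(s\cap[1,n))$ for all $n\in s$. By Theorem 1.7 there is $N$ with $T(\emptyset)\ll_NT(\emptyset)$.

\medskip
\noindent{\bf The sets $s$ and $t$.} We build initial segments $u$ of $s$ and $v$ of $t$, together with an integer $r\ge0$, in such a way that always
\begin{equation}\label{inv}
T(v)\ll_rT(u).
\end{equation}
We start with $u=v=\emptyset$ and $r=N$. At each step we add one point $m\in W(u,v)$, larger than all earlier points, to $u$, to $v$, or to both. We take it in $D(u)$ if it is added to $u$, and in $D(v)$ if it is added to $v$. Almost all $m$ meet these requirements.

Suppose that $v\notin\cB$, and put $F=T(v)_{>v}$. Then $T(vm)\le F\le T(v)$ for all $m\in D(v)$. If $c(v)=0$, we add a point to $v$ only, and (\ref{inv}) persists. If $c(v)\ne0$, we apply Definition 1.1(b) to the root $v$ of $T(v)$. One of three cases occurs.

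\smallskip
\noindent{\sl Case 1:} $r\ge1$ and $F\ll_{r-1}T(u)$. We add a point to $v$ only and replace $r$ by $r-1$.

\smallskip
\noindent{\sl Case 2:} $c(u)=c(v)$ and $F\ll_rT(u)_{>w}$ for some $w\in T(u)$ strictly above $u$. Then $w\in T(um_0)$ for some $m_0\in D(u)$. By (\ref{mon}), for almost all $m$,
\[T(vm)\le F\ll_rT(um_0)\le T(um).\]
We add such an $m$ to both $u$ and $v$.

\smallskip
\noindent{\sl Case 3:} there are $u'<w$ in $T(u)$, both strictly above $u$, with $c(u')=c(v)$ and $F\ll_rT(u)_{>w}$. Then $u',w\in T(um_0)$ for some $m_0\in D(u)$. We have $T(v)\ll_rT(um_0)$, because the root is answered by the pair $u'<w$, and the other elements are answered since $F\ll_rT(um_0)$. By (\ref{mon}), $T(v)\ll_rT(um)$ for almost all $m$. We add such an $m$ to $u$ only.

\smallskip
Since $\cT$ has no infinite chain, after finitely many steps $v\in\cB$. We then add points to $u$ alone until $u\in\cB$, and we set $s=u$, $t=v$.

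Property (iii) holds by construction. Common points are added only in Case 2, which gives (i). A point of nonzero colour is added to $v$ alone only in Case 1. This case occurs at most $N$ times, which gives (ii). \eop

\sect{3. Repeated averages and the lower bounds}

The examples combine three known devices: the repeated averages of [A--M--T], a coding of the beginning of a set by its later part as in [M--R], and Rademacher type colour patterns as in [D--O--S--Z]. The new point is that different colours are carried by averages of different orders. We denote by $(e_n)$ the unit vectors of $c_{00}$.

\stm{3.1. Definition} A {\em block of order $0$} is a singleton $B=\{n\}$, and then $\mu_B=e_n$. A {\em block of order $j+1$} is a union $B$ of $3^n$ blocks $B_1<\dots<B_{3^n}$ of order $j$, where $n=\min B$, and then $\mu_B=3^{-n}\sum_i\mu_{B_i}$.

\medskip
Each $\mu_B$ is a probability measure on $B$. Every infinite set has exactly one initial segment which is a block of order $j$. Every block of order at most $j$ is an initial segment of a block of order $j$.

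\stm{3.2. Lemma} Let $B'$ be a block of order at most $j$.

(a) If $B_1<\dots<B_r$ are blocks of order $j$, then $\sum_i\mu_{B_i}(B')\le2$.

(b) If $B$ is a block of order $j+1$, then $\mu_B(B')\le2\cdot3^{-\min B}$.

\pf For each $j$, (b) follows from (a). Part (a) is clear for $j=0$. To prove it for $j+1$ we may assume that $B'$ has order $j+1$. Then $B'$ is a union of $3^{n'}$ blocks of order $j$, where $n'=\min B'$. At most one $B_i$ with $\min B_i\le n'$ meets $B'$. The $B_i$ with $\min B_i=n>n'$ satisfy $\mu_{B_i}(B')\le2\cdot3^{n'-n}$, by (b) for $j$. Their minima are distinct, so the sum is at most $1+2\sum_{l\ge1}3^{-l}=2$. \eop

Fix an integer $k\ge2$. For $m\in\N$ put $L_m=k^{2^m}$. For $0\le q<2^m$ let $w^{m,q}$ be the word of length $L_m$ which consists of constant runs of length $k^q$, the letters of the runs being $1,2,\dots,k,1,2,\dots$ in cyclic order.

\stm{3.3. Lemma} Let $w=w^{m,q}$ and $w'=w^{m,q'}$ with $q\ne q'$, and let $L=L_m$. Let $(\pi_{il})$ be a nonnegative $L\times L$ matrix whose row and column sums are at most $2$. Suppose that $\pi_{il}>0$ implies $w_i=w'_l$, and that there are no two positive entries $\pi_{il},\pi_{i'l'}$ with $i<i'$ and $l>l'$. Then $\sum_{i,l}\pi_{il}\le6L/k$.

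\pf By symmetry assume that $q<q'$. For each of the $L/k^{q'}$ runs $J$ of $w'$, let $I_J$ be the smallest interval containing all $i$ with $\pi_{il}>0$ for some $l\in J$. If $J<J'$ and both intervals are nonempty, then $\max I_J\le\min I_{J'}$. Hence $\sum_J|I_J|\le2L$. The letter of $J$ occurs in $w$ at no more than $|I_J|/k+k^q$ positions of $I_J$. Therefore
\[\sum_{i,l}\pi_{il}\le2\sum_J\Big(\frac{|I_J|}{k}+k^q\Big)\le\frac{4L}{k}+2Lk^{q-q'}\le\frac{6L}{k}.\]
\eop

\stm{3.4. Definition} Put $R=k^{k+2}$. A set $s$ is {\em special} if it is the union of sets
\[A_1<\dots<A_R<\{m\}<B_1<\dots<B_{L_m}\]
with the following properties. The $A_i$ are blocks of order $k+1$, and their union is denoted by $s_0$. Each $B_i$ is a block of order $w_i$, where $w=w^{m,q}$ and $q=\sum_{n\in s_0}2^{n-1}$. Finally, $\min B_1\ge L_m$. We set $E_s=s\setminus s_0$ and
\begin{align*}
g_s&=-k^{-(k+1)}\chi_{s_0}+e_m+\sum_ik^{-w_i}\chi_{B_i},\\
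h_s&=\frac{k^{k+1}}{R}\sum_i\mu_{A_i}+e_m+\frac1{L_m}\sum_ik^{w_i}\mu_{B_i}.
\end{align*}

Every infinite set contains a special set. Since $L_m>m>R$, all coordinates of $g_s$ and $h_s$ other than the $m$-th have absolute value at most $1/k$. Moreover
\begin{equation}\label{diag}
E_s=\{n:|g_s(n)|\ge k^{-k}\},\qquad\sum_{n\in E_s}g_s(n)h_s(n)=2,\qquad\sum_{n\in E_s}h_s(n)\le2k^k.
\end{equation}

\stm{3.5. Lemma} For all special sets $s$ and $t$ we have $|\langle g_s,h_t\rangle|\le1+10/k$.

\pf We use the notation of Definition 3.4 for $s$, and primes for the corresponding objects of $t$. The coordinates $m$ and $m'$ contribute $1$ if $m=m'$, and at most $2/k$ in absolute value otherwise.

Call the sets $A_i,B_i$ the pieces of $s$, and likewise for $t$. For a piece $Q$ of $t$ put $\rho_Q=1/R$ if $Q\subset t_0$, and $\rho_Q=1/L_{m'}$ otherwise. Then $\rho_Q\le1/R$ and $\sum_Q\rho_Q=2$. A piece $P$ of $s$ of order $i$ and a piece $Q$ of $t$ of order $j$ contribute $\pm k^{j-i}\rho_Q\,\mu_Q(P)$, with the minus sign exactly when $i=k+1$. We sort these pairs into four groups.

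\smallskip
\noindent{\sl Group 1:} $i>j$. The total is at most $2/k$ in absolute value.

\smallskip
\noindent{\sl Group 2:} $i<j$. Here $P$ is one of the $L_m$ blocks $B_l$, and $k^{j-i}\le k^k$. At most one $Q$ with $\min Q\le\min B_1$ meets these blocks, and it contributes at most $k^k/R\le1/k$. If $\min Q>\min B_1\ge L_m$, then by Lemma 3.2(b) the sum of $\mu_Q(P)$ over the relevant $P$ is at most $2L_m3^{-L_m}\le1/L_m\le1/R$. These $Q$ together contribute at most $2k^k/R\le1/k$. So the total is at most $2/k$.

\smallskip
\noindent{\sl Group 3:} $i=j=k+1$. The total is $-\alpha$ with $0\le\alpha\le1$, and $\alpha=1$ if $s_0=t_0$.

\smallskip
\noindent{\sl Group 4:} $i=j\le k$. The total is $\sigma$ with $0\le\sigma\le1$. If $m=m'$ and $s_0\ne t_0$, then $q\ne q'$. In that case put $\pi_{il}=\mu_{B'_l}(B_i)$ when $w_i=w'_l$, and $\pi_{il}=0$ otherwise. By Lemma 3.2(a), and because the blocks are successive, Lemma 3.3 applies. It gives $\sigma\le6/k$.

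\smallskip
If $m\ne m'$, we get $|\langle g_s,h_t\rangle|\le|\sigma-\alpha|+6/k\le1+6/k$. If $m=m'$, we get $|\langle g_s,h_t\rangle|\le1-\alpha+\sigma+4/k$, where either $\alpha=1$ or $\sigma\le6/k$. \eop

\stm{3.6. Proposition} Let $\de=k^{-k}$ and $\theta<2k/(k+10)$.

(a) There is a normalized weakly null sequence no subsequence of which is $\de$-near unconditional, or quasi-greedy, with constant $\theta$.

(b) There is a normalized weakly null sequence no subsequence of which is $\de$-convex unconditional with constant $\theta$.

\pf Define two norms on $c_{00}$ by taking suprema over the special sets:
\[\|x\|_h=\max\{\|x\|_\infty,\ \sup_t|\langle x,h_t\rangle|\},\qquad\|x\|_g=\max\{\|x\|_\infty,\ \sup_s|\langle g_s,x\rangle|\}.\]
The sequence $(e_n)$ is normalized in both.

No infinite set is a pointwise limit of special sets. Indeed, reading an infinite set from the left determines $A_1,\dots,A_R$, $m$ and $B_1,\dots,B_{L_m}$, and no special set properly extends their union. So the pointwise closure $\mathcal K$ of $\{e_n\}\cup\{h_t\}$ is a compact set of finitely supported sequences. The space $(c_{00},\|\cdot\|_h)$ embeds isometrically in $C(\mathcal K)$, and $(e_n)$ becomes a bounded pointwise null sequence. Hence it is weakly null. The same argument applies to $\|\cdot\|_g$.

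Given $M\in[\N]$, take a special set $s\subset M$. By Lemma 3.5 and (\ref{diag}),
\[\|g_s\|_h\le1+10/k,\qquad\|E_sg_s\|_h\ge2,\]
and $E_s=\{n:|g_s(n)|\ge\de\}$. This proves (a). Similarly
\[\|h_s\|_g\le1+10/k,\qquad\|E_sh_s\|_g\ge2\ge\de\sum_{n\in E_s}|h_s(n)|.\]
This proves (b). \eop

\stm{3.7. Remark} Changing the signs of $h_s$ on $s_0$ gives a vector of $\|\cdot\|_g$-norm at least $3$, while $\sum_nh_s(n)\le2k^{k+1}$. So for every $\de'<3/(2k^{k+1})$, a modulus of any subsequence satisfies $C(\de')\le(1+10/k)\de'/3$. Hence the number $1/4$ in Theorem A(b) cannot be replaced by a number larger than $1/3$.

\sect{4. The main results}

Throughout this section $(x_n)$ is a normalized weakly null sequence in a Banach space $X$. After passing to a subsequence we assume that it is basic with constant at most $2$. Then $|a_n|\le4\|x\|$ for $x=\sum a_nx_n$. The three upper bounds all come from the next proposition.

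\stm{4.1. Proposition} Let $0<\de\le1$ and $\e>0$. Let $I\subset\N$ be finite and let $M_0\in[\N]$ satisfy $I<M_0$. Then there are $M\in[M_0]$ and $N\in\N$ with the following property. Let $x=\sum_{n\in I\cup M}a_nx_n$ be a finite combination with $\|x\|\le1$, let $f\in B_{X^*}$, and let $E\subset M$ be a finite set such that either

(I) $|a_n|\ge\de$ for all $n\in E$, \quad or \quad (II) $|f(x_n)|\ge\de$ for all $n\in E$.

\noindent Then there is $H\subset E$ with $|H|\le N$ such that
\[f(Ix)+f((E\setminus H)x)\le1+\e.\]

\pf The conclusion survives shrinking $M$ and increasing $N$, so we may treat (I) and (II) separately. Fix one of them and suppose that the proposition fails for it. Choose $0<\eta<1$ with
\begin{equation}\label{eta}
(1-\eta)(1+\e)-(4|I|+16)\eta>1.
\end{equation}

\noindent{\bf The front and its colouring.} Call a nonempty finite set $s\subset M_0$ {\em bad} if there are $y_s=\sum_{n\in I\cup s}\alpha_s(n)x_n$ with $\|y_s\|\le1$, $f_s\in B_{X^*}$, and $E_s\subset s$ satisfying the fixed condition, such that
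\begin{equation}\label{bad}
f_s(Iy_s)+f_s((E_s\setminus H)y_s)>1+\e\quad\text{whenever }H\subset E_s,\ |H|\le\min s.
\end{equation}
The failure of the proposition for $M$ and $N=\min M$ shows that every $M\in[M_0]$ has a bad initial segment. So the bad sets without a bad proper initial segment form a front $\cB$ on $M_0$.

For $s\in\cB$ fix witnesses as above. Put $\alpha_s(n)=0$ for $n\notin I\cup s$, and $\beta_s(n)=f_s(x_n)$ for all $n$. We may assume that $\alpha_s(n)\beta_s(n)>0$ for all $n\in E_s$, since removing the other points from $E_s$ preserves (\ref{bad}).

Partition $\{r:\de\le|r|\le4\}$ into finitely many cells such that the ratio of any two numbers in one cell is at least $1-\eta$. For $n\in E_s$ let $c_s(n)$ be the cell containing $\alpha_s(n)$ in case (I), and the cell containing $\beta_s(n)$ in case (II). For $n\in s\setminus E_s$ let $c_s(n)=0$. Fix a free ultrafilter $\cU$ on $M_0$, and let $N$ be given by Theorem 2.2.

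\medskip
\noindent{\bf The sets $W(u,v)$.} Working downwards from $\cB$, define for $u\in\cT\setminus\cB$
\[f_u=\text{weak}^*\text{-}\lim_{m\to\cU}f_{um},\qquad\alpha_u(n)=\lim_{m\to\cU}\alpha_{um}(n),\qquad\beta_u(n)=f_u(x_n).\]
Since $(x_n)$ is weakly null, $\beta_u\in c_0$ for every $u\in\cT$. Given $u,v\in\cT$, put $l=|u\cup v|+1$. Let $W(u,v)$ be the set of $m\in M_0$, larger than $N$ and than all points of $u\cup v$, such that for both $w=u$ and $w=v$ we have $|\beta_w(m)|<\eta2^{-l}$ and, if $w\notin\cB$,
\[\sum_{j\in I\cup u\cup v}\big(|\alpha_{wm}(j)-\alpha_w(j)|+|\beta_{wm}(j)-\beta_w(j)|\big)<\eta2^{-l}.\]
Then $W(u,v)\in\cU$. Take $s,t\in\cB$ as in Theorem 2.2. For $j\in s\setminus t$ we have
\[|\beta_t(j)|\le|\beta_{t\cap[1,j)}(j)|+\sum_{m\in t,\ m>j}|\beta_{t\cap[1,m]}(j)-\beta_{t\cap[1,m)}(j)|.\]
Different points of $s\cup t$ correspond to different values of $l$. So, summing over $j$ and arguing symmetrically, we get
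\begin{equation}\label{off}
\sum_{j\in s\setminus t}|\beta_t(j)|<2\eta,\qquad\sum_{j\in t\setminus s}|\beta_s(j)|<2\eta.
\end{equation}
Comparing both $s$ and $t$ with $\emptyset$ in the same way gives
\begin{equation}\label{head}
\sum_{j\in I}\big(|\alpha_s(j)-\alpha_t(j)|+|\beta_s(j)-\beta_t(j)|\big)<2\eta.
\end{equation}

\noindent{\bf The contradiction.} By Theorem 2.2, $s\cap t\subset E_t$, and the set $H=E_t\setminus s$ satisfies $|H|\le N\le\min t$. Put
\[p=f_t(Iy_t),\qquad\sigma=\sum_{n\in s\cap t}\alpha_t(n)\beta_t(n).\]
Then $|p|\le4|I|$, and $p+\sigma>1+\e$ by (\ref{bad}).

In case (I) we have $\alpha_s(n)\beta_t(n)\ge(1-\eta)\alpha_t(n)\beta_t(n)$ for $n\in s\cap t$, because the colours agree. Together with (\ref{off}) and (\ref{head}) this gives
\[1\ge f_t(y_s)\ge p+(1-\eta)\sigma-16\eta.\]
In case (II) we have $\alpha_t(n)\beta_s(n)\ge(1-\eta)\alpha_t(n)\beta_t(n)$ for $n\in s\cap t$, and we get the same lower bound for $f_s(y_t)\le1$. In both cases
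\[1\ge(1-\eta)(p+\sigma)-(4|I|+16)\eta,\]
which contradicts (\ref{eta}). \eop

\stm{4.2. Corollary} For $0<\de\le1$ and $\e>0$ there is a subsequence of $(x_n)$ such that $f(Ex)\le2+\e$ whenever $x$ is in its span, $\|x\|\le1$, $f\in B_{X^*}$, and $E$ is a finite set of its indices satisfying (I) or (II).

\pf Apply Proposition 4.1 with $I=\emptyset$ and $\e/2$. Then apply Theorem 0.2(a) with $q=N$ and $\e/2$. \eop

\noindent{\bf Proof of Theorem A.} (a) Proposition 3.6(b) gives $\sup_\de A(\de)\ge2$. For the upper bound let $0<\eta<1$, and pass to the subsequence given by Corollary 4.2 for the numbers $\eta\de$ and $\eta$. Suppose that $\|x\|=1$ and $\de\sum_{n\in E}|a_n|\le\|Ex\|$. Choose $f\in B_{X^*}$ norming $Ex$, and split $E$ according to whether $|f(x_n)|\ge\eta\de$ or not. We get
\[\|Ex\|\le2+\eta+\eta\de\sum_{n\in E}|a_n|\le2+\eta+\eta\|Ex\|.\]
So $A(\de)\le(2+\eta)/(1-\eta)$ for every $\eta$, and $A(\de)\le2$.

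(b) We stay with the same subsequence for a moment. Let $x=\sum a_nx_n$ and $y=\sum\varepsilon_na_nx_n$ be finite sums with $\sum|a_n|\le1$, and let $f\in B_{X^*}$ norm $x$. Corollary 4.2, applied to $y$ with $f$ and with $-f$, shows that the sum of $|a_nf(x_n)|$ over the $n$ with $|f(x_n)|\ge\eta\de$ is at most $(4+2\eta)\|y\|$. Hence
\begin{equation}\label{sign}
\|x\|\le(4+2\eta)\|y\|+\eta\de.
\end{equation}
By continuity this also holds for infinite sums.

Now let $C$ be given. Choose $\eta$ so small that $\kappa=(4+2\eta)/(1-\eta)$ satisfies $C(\de)\le\de/\kappa$ for all $\de$. Then choose $1=\de_0>\de_1>\cdots$ tending to $0$ such that
\[C(\de)\le\frac{\de}{\kappa(1+8k)}\quad\text{for }\de<\de_k.\]
By diagonalization we may assume that, for each $k\ge0$, the sequence $(x_n)_{n>k}$ satisfies (\ref{sign}) with $\de_{k+1}$ in place of $\de$.

Let $\sum|a_n|\le1$ and $\|x\|>\de$, where $\de_{k+1}\le\de<\de_k$. Since $\sum_{n\le k}|a_n|\le4k\|y\|$, applying (\ref{sign}) to the tails of $x$ and $y$ gives
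\[\de<4k\|y\|+(4+2\eta)(1+4k)\|y\|+\eta\de\le(4+2\eta)(1+8k)\|y\|+\eta\de.\]
Therefore $\|y\|>\de/(\kappa(1+8k))\ge C(\de)$.

Finally, suppose that a sequence has a modulus with $C(\de)\ge b\de$ for some $b>0$ and arbitrarily small $\de$. Given a finite combination $x\ne0$, rescale it to have norm $2\de$ for such a $\de$, so small that the sum of the moduli of the coefficients becomes at most $1$. We obtain $\|y\|\ge b\|x\|/2$ for every change of signs $y$ of $x$. So the sequence is unconditional. By [M--R] this cannot always be achieved by passing to a subsequence. \eop

\noindent{\bf Proof of Theorem B.} Proposition 3.6(a) gives $\sup_\de K(\de)\ge2$. Let $0<\eta<1$. By diagonalization we may assume that, for each $k\ge0$, the sequence $(x_n)_{n>k}$ satisfies Corollary 4.2 for the numbers $\eta\de/(2k+2)$ and $\eta$.

Let $x=\sum a_nx_n\ne0$ with $\sup|a_n|\le1$, and let $E\subset\{n:|a_n|\ge\de\}$. Put $r=\|x\|$ and $k=\lfloor\eta r\rfloor$. Write $x=x'+x''$, where $x'=\sum_{n\le k}a_nx_n$. Then $\|x'\|$ and $\|Ex'\|$ are at most $k\le\eta r$. The vector $x''/((1+\eta)r)$ has norm at most $1$, and its coefficients on $E\cap(k,\infty)$ have modulus at least $\de/(2r)\ge\eta\de/(2k+2)$. Hence
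\[\|Ex\|\le\eta r+(2+\eta)(1+\eta)r.\]
Since $\eta$ was arbitrary, $K(\de)\le2$. \eop

For the constant in Theorem C we need one more lemma.

\stm{4.3. Lemma} Let $(z_i)$ be a sequence with $\|\sum b_iz_i\|\le\Lambda\max|b_i|$ for all finite sums, and let $\eta>0$. Then there is $q\in\N$ such that every finite sequence $(b_i)$ in $[-4,4]$ has a subsequence $b_{i_1},\dots,b_{i_p}$ with $p\le q$ and
\[\Big\|\sum_ib_iz_i\Big\|\le\Big\|\sum_{l=1}^pb_{i_l}z_l\Big\|+\eta.\]

\pf Fix a finite $\eta/(3\Lambda)$-net of $[-4,4]$. For a word $w$ over this net put $\nu(w)=\|\sum w_iz_i\|\le4\Lambda$. For each integer $j\ge0$, the set $\{w:\nu(w)\ge j\eta/3\}$ has finitely many minimal elements in the subsequence order, by Higman's lemma. It is empty for large $j$. Let $q$ bound the lengths of all these minimal words. Then every word $w$ has a subsequence $w'$ of length at most $q$ with $\nu(w)\le\nu(w')+\eta/3$. Approximating $(b_i)$ by a word costs $\eta/3$ on each side of the inequality. \eop

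\noindent{\bf Proof of Theorem C.} The optimality follows from Proposition 3.6(a). For the upper bound, by Theorem 0.2(b) we may assume that $(x_n)$ generates a spreading model $(z_i)$ equivalent to the basis of $c_0$. Let $0<\eta<1$ and take $q$ from Lemma 4.3. By Theorem 0.2(a) we may also assume that
\begin{equation}\label{odell}
\|Hx\|\le(1+\eta)\|x\|\quad\text{whenever }|H|\le q.
\end{equation}

We choose inductively infinite sets $M_0\supset M_1\supset\cdots$ and integers $N_k$, and we put $n_{k+1}=\min M_k$ and $I_k=\{n_1,\dots,n_k\}$. We require that $I_k<M_k$ and that:

(i) $M_k$ and $N_k$ satisfy Proposition 4.1 for the set $I_k$, with $\de=\eta/(k+1)$ and $\e=\eta$;

(ii) $\big|\,\|\sum_{l\le r}b_lx_{m_l}\|-\|\sum_{l\le r}b_lz_l\|\,\big|\le\eta$ whenever $r\le N_k$, $m_1<\dots<m_r$ lie in $M_k$, and $|b_l|\le4$.

\noindent Once (i) holds, (ii) is obtained by deleting finitely many points of $M_k$.

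Let $x=\sum a_nx_n$ be in the span of $(x_{n_k})$, with $\|x\|=1$. If $H\subset M_k$ and $|H|\le N_k$, then (ii) and Lemma 4.3 give $H'\subset H$ with $|H'|\le q$ and $\|Hx\|\le\|H'x\|+3\eta$. By (\ref{odell}),
\begin{equation}\label{few}
\|Hx\|\le1+4\eta.
\end{equation}

Let $\tau>0$ and $G=\{n:|a_n|\ge\tau\}$. Put $k=\lfloor\eta/\tau\rfloor$ and $E=G\setminus I_k$. Then $E\subset M_k$, $\tau>\eta/(k+1)$, and
\[\|Gx-I_kx-Ex\|\le k\tau\le\eta.\]
Choose $f\in B_{X^*}$ norming $Gx$, and take $H\subset E$ as given by (i). Using (\ref{few}) we obtain
\[\|Gx\|\le\eta+f(I_kx)+f((E\setminus H)x)+f(Hx)\le2+6\eta.\]
\eop

We end with two corollaries. The first was stated in the introduction. The second answers a further question raised in [D--O--S--Z].

\stm{4.4. Corollary} Every infinite dimensional Banach space contains a quasi-greedy basic sequence.

\pf By Rosenthal's theorem [R], the space contains either a sequence equivalent to the basis of $\ell^1$, which is quasi-greedy, or a normalized weakly null sequence. In the second case Theorem C applies. \eop

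\stm{4.5. Corollary} Let $\e>0$. Every normalized sequence equivalent to the basis of $c_0$ has a subsequence such that $\|Ex\|\le(2+\e)\|x\|$ for all $x$ in its span and all sets $E$.

\pf Suppose that $\|\sum b_nx_n\|\le\Lambda\max|b_n|$, and assume that $\e\le1$. Apply Corollary 4.2 for the numbers $\de=\e/(2\Lambda)$ and $\e/2$. If $\|x\|=1$, the coefficients of modulus less than $\de$ contribute at most $\e/2$ to $\|Ex\|$. The others contribute at most $2+\e/2$. \eop

\bigskip
\begin{center}{\bf REFERENCES}\end{center}
\small
\begin{description}
\itemsep=0pt
\item[{[A--M--T]}] {\sc S. A. Argyros, S. Mercourakis} and {\sc A. Tsarpalias,} {\em Convex unconditionality and summability of weakly null sequences,} Israel J. Math. 107 (1998), 157--193.
\item[{[C--D]}] {\sc R. M. Causey} and {\sc S. J. Dilworth,} {\em Almost isometric constants for partial unconditionality,} Proc. Amer. Math. Soc. 144 (2016), 3397--3404.
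\item[{[D--K--K]}] {\sc S. J. Dilworth, N. J. Kalton} and {\sc D. Kutzarova,} {\em On the existence of almost greedy bases in Banach spaces,} Studia Math. 159 (2003), 67--101.
\item[{[D--O--S--Z]}] {\sc S. J. Dilworth, E. Odell, Th. Schlumprecht} and {\sc A. Zs\'ak,} {\em Partial unconditionality,} Houston J. Math. 35 (2009), 1251--1311; arXiv:math/0510609.
\item[{[D--L--T]}] {\sc P. Dodos, J. Lopez-Abad} and {\sc S. Todorcevic,} {\em Banach spaces and Ramsey theory: some open problems,} arXiv:1006.2668.
\item[{[E]}] {\sc J. Elton,} {\em Weakly null normalized sequences in Banach spaces,} Thesis, Yale University, 1978.
\item[{[G--M]}] {\sc W. T. Gowers} and {\sc B. Maurey,} {\em The unconditional basic sequence problem,} J. Amer. Math. Soc. 6 (1993), 851--874.
\item[{[H]}] {\sc G. Higman,} {\em Ordering by divisibility in abstract algebras,} Proc. London Math. Soc. (3) 2 (1952), 326--336.
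\item[{[J]}] {\sc P. Jullien,} {\em Contribution \`a l'\'etude des types d'ordres dispers\'es,} Thesis, Marseille, 1969.
\item[{[K--T]}] {\sc S. V. Konyagin} and {\sc V. N. Temlyakov,} {\em A remark on greedy approximation in Banach spaces,} East J. Approx. 5 (1999), 365--379.
\item[{[L]}] {\sc R. Laver,} {\em On Fra\"{\i}ss\'e's order type conjecture,} Ann. of Math. 93 (1971), 89--111.
\item[{[M--R]}] {\sc B. Maurey} and {\sc H. P. Rosenthal,} {\em Normalized weakly null sequence with no unconditional subsequence,} Studia Math. 61 (1977), 77--98.
\item[{[N--W]}] {\sc C. St. J. A. Nash-Williams,} {\em On well-quasi-ordering infinite trees,} Proc. Cambridge Philos. Soc. 61 (1965), 697--720.
\item[{[O]}] {\sc E. Odell,} {\em On Schreier unconditional sequences,} Contemp. Math. 144 (1993), 197--201.
\item[{[R]}] {\sc H. P. Rosenthal,} {\em A characterization of Banach spaces containing $\ell^1$,} Proc. Nat. Acad. Sci. USA 71 (1974), 2411--2413.
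\end{description}

\end{document}
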